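\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Poi}{Poi}

\begin{document}
\title[Absolutely continuous spectrum of Galton--Watson trees]{The absolutely continuous spectrum of Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the adjacency operator of an infinite Poisson Galton--Watson tree has absolutely continuous spectrum whenever the mean degree exceeds a constant $c_0<e$. Above $e$, this spectrum contains an interval around zero. Previously, its existence was known only for large mean degree, and $e$ was a candidate for the threshold. We also show that the Karp--Sipser core has purely absolutely continuous spectrum near zero, as Arras and Bordenave expected. The main tool is a non-perturbative result on general Galton--Watson trees: delocalization is an open condition, jointly in the energy and the degree distribution.
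\end{abstract}

\maketitle

\section{Introduction}

Let $(T,o)$ be a locally finite rooted tree whose adjacency operator $A$ is essentially self-adjoint. The \emph{spectral measure} $\nu_{T,o}$ is the probability measure on $\R$ determined by
\[G_o(z):=\langle (A-z)^{-1}\chi_o,\chi_o\rangle=\int\frac{d\nu_{T,o}(x)}{x-z},\qquad z\in\HH,\]
where $\HH$ is the open upper half-plane and $\chi_o$ is the indicator of the root. On a tree, this is also the \emph{matching measure}.

The atoms of these measures were studied by Salez~\cite{salez} for unimodular trees, and by Bencs and M\'esz\'aros~\cite{bm} for general graphs. At a given energy $\theta$, the latter paper sorts the vertices into essential, positive and neutral ones. Essential vertices carry an atom at $\theta$, and positive vertices have no extended states there. Here we study the part of the spectrum that comes from neutral vertices.

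The basic example is the Galton--Watson tree with $\Poi(c)$ offspring, which is the local limit of the Erd\H{o}s--R\'enyi graph $G(n,c/n)$. The \emph{quantum percolation problem} asks for which $c$ the random measure $\nu_{T,o}$ has an absolutely continuous part.

\begin{theorem}\label{thm:main}
There is a constant $c_0<e$ with the following property. Let $c>c_0$, and let $T$ be the Galton--Watson tree with $\Poi(c)$ offspring. There is a deterministic open interval $I\neq\emptyset$ such that, almost surely on the event that $T$ is infinite, the absolutely continuous part of $\nu_{T,o}$ has positive density almost everywhere on $I$. If $c>e$, one can take $I$ to contain $0$.
\end{theorem}

Arras and Bordenave~\cite{ab} obtained an absolutely continuous part for all sufficiently large $c$. Their theorem, like the earlier ones of Keller~\cite{keller} and Bordenave~\cite{bordenave}, needs an offspring distribution with small relative fluctuations. For the \emph{expected} measure $\E\nu_{T,o}$, Bordenave, Sen and Vir\'ag~\cite{bsv} found a continuous part for every $c>1$, and Coste and Salez~\cite{cs} confirmed the prediction of Bauer and Golinelli~\cite{bg} that extended states at zero appear at $c=e$. Results on the expected measure do not give absolute continuity of $\nu_{T,o}$. For percolation on regular trees, Becker and Oltman~\cite{bo} showed that slightly supercritical clusters have no absolutely continuous spectrum.

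Two candidates for the Poisson threshold are discussed in \cite{ab}: the value $e$, and a value near $1.42$ going back to Harris~\cite{harris}. Theorem~\ref{thm:main} rules out the first.

We deduce Theorem~\ref{thm:main} from a general result. Let $\mathcal P$ be the set of probability distributions $\pi$ on $\{0,1,2,\dots\}$ with finite second moment such that $\pi_k>0$ for some $k\ge3$. We give it the metric $\sum_k k|\pi_k-\pi'_k|$. Write $d$ for the mean of $\pi$, and set $\hat\pi_k=(k+1)\pi_{k+1}/d$. In the \emph{unimodular Galton--Watson tree} $(T,o)$ with degree distribution $\pi$, the root has offspring distribution $\pi$ and all other vertices have offspring distribution $\hat\pi$. Let $g(z)$ be the analogue of $G_o(z)$ for the tree in which the root also has offspring distribution $\hat\pi$. In the Poisson case, $\hat\pi=\pi$.

We call $\theta\in\R$ \emph{delocalized} if there is a compact set $K\subset\HH$ with
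\[\limsup_{\eta\downarrow0}\P(g(\theta+i\eta)\in K)>0.\]
The set of delocalized energies is denoted by $\Sigma(\pi)$. Since $g(\theta+i\eta)$ tends to $\infty$ at an essential root and to $0$ at a positive root, only neutral roots contribute to this limit.

\begin{theorem}\label{thm:open}\hfill
\begin{enumerate}[(a)]
\item For every smooth compactly supported $f:\HH\to[0,1]$, the function $(\pi,z)\mapsto\E f(g(z))$ has a continuous extension to $\mathcal P\times(\HH\cup\R)$.
\item The set $\{(\pi,\theta):\theta\in\Sigma(\pi)\}$ is open in $\mathcal P\times\R$.
\item Let $\pi\in\mathcal P$. Almost surely on the event that $T$ is infinite, the absolutely continuous part of $\nu_{T,o}$ is equivalent to Lebesgue measure on $\Sigma(\pi)$.
\end{enumerate}
\end{theorem}

Thus one delocalized energy gives an interval of absolutely continuous spectrum, which persists under small changes of $\pi$. The tree need not be close to a regular tree. It may have leaves, and the energy may be an eigenvalue.

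To find a delocalized energy, we look at zero, where the problem is one about matchings. Let $\varphi$ and $\hat\varphi$ be the generating functions of $\pi$ and $\hat\pi$. Following \cite{bls,cs}, put
\[M(x)=\varphi(x)+(1-x)\varphi'(x)+\varphi(1-\hat\varphi(x))-1,\qquad x\in[0,1],\]
and let $x_*\in(0,1)$ be the unique solution of $x_*=1-\hat\varphi(x_*)$.

\begin{theorem}\label{thm:zero}
If $\pi\in\mathcal P$ and $M(x_*)<\max M$, then $0\in\Sigma(\pi)$. This applies to $\Poi(c)$ with $c>e$. It also applies to Bernoulli bond percolation on the $n$-regular tree, $n\ge3$, with parameter $p>n^{n-2}/(n-1)^{n-1}$.
\end{theorem}

For example, $p>3/4$ is enough on the $3$-regular tree.

The \emph{Karp--Sipser core} is what remains after repeatedly deleting a leaf together with its neighbor. For $c>e$, the core of the Poisson tree, seen from one of its vertices, is a unimodular Galton--Watson tree whose degrees are Poisson conditioned to be at least $2$. The next theorem was proved for large $\lambda$ in \cite{ab}, where it is predicted for all $\lambda$.

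\begin{theorem}\label{thm:core}
Let $\lambda>0$, and let $\pi$ be $\Poi(\lambda)$ conditioned to be at least $2$. There is a deterministic open interval around $0$ on which $\nu_{T,o}$ is almost surely purely absolutely continuous, with almost everywhere positive density.
\end{theorem}

At $c=e$ the core is empty and zero is not delocalized. We pass below $e$ by finding delocalized energies close to zero.

\begin{theorem}\label{thm:crit}
Let $\pi=\Poi(e)$. Then $\Sigma(\pi)$ meets every neighborhood of $0$. Moreover, for every $\gamma>0$,
\[\limsup_{t\downarrow0}t^{-\gamma}\,\E\nu_{T,o}([-t,t]\setminus\{0\})=\infty.\]
\end{theorem}

In particular, there are extended states at zero in the sense of \cite{cs} at $c=e$, the case left open there.

Our starting point is the hyperbolic derivative $\delta=\im z\cdot g'/\im g$. Up to a rotation and a source term, $\delta$ at a vertex is an average of its values at the children. The Mass-Transport Principle bounds the loss in Jensen's inequality for this average in terms of the expected spectral measure alone. An integrality argument then makes this bound integrable along every vertical line.

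Several ingredients have precedents in work on the Anderson model on trees, for which Klein~\cite{klein} first established absolutely continuous spectrum. Aizenman, Sims and Warzel~\cite{asw} used the loss in Jensen's inequality to compare siblings. Froese, Hasler and Spitzer~\cite{fhs} used hyperbolic geometry and the rotation between generations. Our edge weights are a form of the current considered by Miller and Derrida~\cite{md}. A different non-perturbative criterion, for potentials with a regular density, is due to Aizenman and Warzel~\cite{aw}. The integrality argument is that of L\"uck~\cite{luck}, applied to differences of eigenvalues. The mechanism behind Lemma~\ref{lem:spread} is the spreading of the logarithmic resistance in critical series-parallel networks, see \cite{hj,hipster}.

Section~\ref{sec:pre} collects the known facts that we use. Section~\ref{sec:move} contains the main differential inequality, and Section~\ref{sec:open} derives Theorem~\ref{thm:open} from it. Theorems~\ref{thm:zero} and~\ref{thm:core} are proved in Section~\ref{sec:zero}, and Theorems~\ref{thm:crit} and~\ref{thm:main} in Section~\ref{sec:crit}. We close with open questions.

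\section{Preliminaries}\label{sec:pre}

\subsection{Unimodular Galton--Watson trees}
Let $\pi\in\mathcal P$ and $\nu=\E\nu_{T,o}$. The Mass-Transport Principle~\cite{al} gives
\begin{equation}\label{eq:mtp}
\E\sum_{u\sim o}\Phi(T,o,u)=\E\sum_{u\sim o}\Phi(T,u,o)
\end{equation}
for every non-negative measurable function $\Phi$ on bi-rooted trees. We also use the following standard facts, see \cite{bl,bls}.
\begin{enumerate}[(F1)]
\item Almost surely, the adjacency operators of $T$ and of the trees obtained by deleting an edge are essentially self-adjoint.
\item The law of $g(z)$ is weakly continuous in $(\pi,z)\in\mathcal P\times\HH$. Indeed, local convergence to an essentially self-adjoint limit implies convergence of the resolvents.
\item There are finite graphs with average degree tending to $d$ whose empirical eigenvalue distributions converge weakly to $\nu$.
\end{enumerate}

\subsection{Spectral definitions}
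We write $z=\theta+i\eta$. For an edge $uv$, let $g_{uv}$ be the diagonal resolvent entry at $u$ in the forest $T-v$. The Schur complement formula reads
\begin{equation}\label{eq:rec}
G_v=-\Big(z+\sum_{u\sim v}g_{uv}\Big)^{-1},\qquad
g_{vu}=-\Big(z+\sum_{w\sim v,\,w\ne u}g_{wv}\Big)^{-1}.
\end{equation}
Given the degree of the root, the functions $g_{uo}$, $u\sim o$, are independent copies of $g$. Define
\[h=\im g,\qquad \delta=\frac{\eta g'}{h},\]
and similarly $h_{uv}$ and $\delta_{uv}$. The integral representation of $g$ shows that $|\delta|\le1$. Differentiating \eqref{eq:rec} and taking its imaginary part, we get
\begin{equation}\label{eq:delta}
h_{vu}=|g_{vu}|^2\Big(\eta+\sum_w h_{wv}\Big),\qquad
\delta_{vu}=\frac{g_{vu}^2}{|g_{vu}|^2}\cdot\frac{\eta+\sum_w h_{wv}\delta_{wv}}{\eta+\sum_w h_{wv}},
\end{equation}
where $w$ runs over the neighbors of $v$ other than $u$. Finally, let
\[S(z)=\E G_o(z),\qquad \Delta(z)=\eta\im S(z)-\eta^2|S'(z)|\ge0 .\]

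\subsection{Essential, neutral and positive vertices at zero}\label{sec:types}
Spectral measures of trees are symmetric, so for $t>0$ we have $g(it)=iy$ with $y=y(t)>0$. As $t\downarrow0$, the quantity $ty$ decreases to a limit $\alpha$, and $y/t$ increases to a limit $\beta\le\infty$. In terms of the children of the root,
\begin{equation}\label{eq:ab}
\frac1y=t+\sum_iy_i,\qquad \frac1\alpha=1+\sum_i\beta_i,\qquad \frac1\beta=\sum_i\alpha_i.
\end{equation}
The root is \emph{essential} if $\alpha>0$, \emph{positive} if $\beta<\infty$, and \emph{neutral} otherwise. We need two known results.
\begin{enumerate}[(F1)]\setcounter{enumi}{3}
\item We have $\nu(\{0\})=\max M$, by \cite[Theorem 2]{bls}.
\item For $\pi=\Poi(e)$, the root is essential with probability $1/e$ and positive with probability $1-1/e$, see \cite{bls} and \cite[Section 3.1]{cs}.
\end{enumerate}

\section{The effect of moving the spectral parameter}\label{sec:move}

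Fix $q\in(1,2]$. For $a,b\in\mathbb C$, let
\[B(a,b)=|a|^q+|b|^q-2\Big|\frac{a+b}2\Big|^q\ge0.\]
The function $B(1,\cdot)$ is continuous, vanishes only at $1$, and tends to infinity at infinity. By homogeneity and rotation invariance, for each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
\begin{equation}\label{eq:B}
|a-b|\ge\varepsilon|a|\quad\Longrightarrow\quad |a|^q\le C_\varepsilon B(a,b).
\end{equation}

\subsection{An inequality for siblings}

\begin{lemma}\label{lem:sib}
Let $k\ge3$, let $K\subset\HH$ be compact, and let $z\in\HH$ with $|z|\le R$. If $(g_1,\delta_1)$ and $(g_2,\delta_2)$ are independent copies of $(g,\delta)$, then
\[\pi_k\,\P(g\in K)^{k-2}\,\E\big[B(\delta_1,\delta_2);\,g_1,g_2\in K\big]\le C\Delta(z),\]
where $C$ depends only on $k$, $K$ and $R$.
\end{lemma}
\begin{proof}
Put $H=\eta+\sum_{u\sim o}h_{uo}$, so that $\im G_o=|G_o|^2H$ and $|G_o|H\le1$. By \eqref{eq:rec}, we have $G_o=g_{ou}/(1-g_{ou}g_{uo})$ for $u\sim o$. Hence
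\[J_{ou}:=\frac{h_{ou}h_{uo}}{|1-g_{ou}g_{uo}|^2}=|G_o|^2h_{uo}(H-h_{uo}).\]
This weight is symmetric in $o$ and $u$, and $\sum_{u\sim o}J_{ou}\le1$. Define
\[\Gamma_u=\eta+\sum_{w\sim o,\,w\neq u}h_{wo}|\delta_{wo}|^q-(H-h_{uo})|\delta_{ou}|^q.\]
By \eqref{eq:delta}, this is the loss in Jensen's inequality for the measure with mass $\eta$ at $1$ and mass $h_{wo}$ at $\delta_{wo}$, $w\ne u$. So $\Gamma_u\ge0$. Exchanging the order of summation gives
\begin{align*}
|G_o|^2\sum_{u\sim o}h_{uo}\Gamma_u
={}&\sum_{u\sim o}J_{ou}\big(|\delta_{uo}|^q-|\delta_{ou}|^q\big)\\
&+\eta|G_o|^2\Big(H-\eta-\sum_{u\sim o}h_{uo}|\delta_{uo}|^q\Big).
\end{align*}
The first sum on the right has expectation zero by \eqref{eq:mtp}. For the second term, let
\[s=\frac{|\eta+\sum_uh_{uo}\delta_{uo}|}{H}=\frac{\eta|G_o'|}{\im G_o}\in[0,1].\]
By Jensen's inequality, that term is at most $\eta\im G_o\,(1-s^q)\le2\eta\im G_o\,(1-s)$. Since $\E|G_o'|\ge|S'|$, we conclude that
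\begin{equation}\label{eq:budget}
\E\,|G_o|^2\sum_{u\sim o}h_{uo}\Gamma_u\le2\Delta(z).
\end{equation}

Now restrict to the event that $o$ has exactly $k$ neighbors $u_1,\dots,u_k$, and all $g_{u_io}$ lie in $K$. On this event, $|G_o|$ is bounded below, and $h_{u_io}\ge h_K:=\min_K\im$. In the measure defining $\Gamma_{u_3}$, move mass $h_K$ from each of $\delta_{u_1o}$ and $\delta_{u_2o}$ to their midpoint. The barycenter does not change, so Jensen's inequality gives $\Gamma_{u_3}\ge h_KB(\delta_{u_1o},\delta_{u_2o})$. The lemma follows from \eqref{eq:budget} and independence.
\end{proof}

\subsection{A differential inequality}
When $\Delta$ is small, Lemma~\ref{lem:sib} says that $\delta$ is nearly deterministic on the event $g\in K$. The rotation in \eqref{eq:delta} forces its value to be nearly zero.

\begin{lemma}\label{lem:diff}
Suppose that $\pi_k>0$ and $\hat\pi_\ell>0$, where $k\ge3$ and $\ell\ge1$. Let $f:\HH\to[0,1]$ be smooth and compactly supported, and let $\Psi(z)=\E f(g(z))$. For $z\in\HH$ with $|z|\le R$, we have
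\[\eta\,\big|\nabla\big(\Psi^{(k+\ell-1)/q}\big)(z)\big|\le C\big(\Delta(z)^{1/q}+\eta\big).\]
Here $C$ depends only on $f,R,q,k,\ell$ and on lower bounds for $\pi_k$ and $\hat\pi_\ell$.
\end{lemma}
\begin{proof}
Let $K$ be the support of $f$, and let $p=\P(g(z)\in K)$. The function $\Psi$ is continuously differentiable, and
\begin{equation}\label{eq:grad}
\Psi\le p,\qquad \eta|\nabla\Psi|\le C\,\E[|\delta|;\,g\in K].
\end{equation}
We may therefore assume that $p>0$. Choose a compact set $K'$ with $K\subset K'\subset\HH$ that contains $-(z+x_1+\dots+x_\ell)^{-1}$ for all $x_i\in K$ and all $z\in\HH$ with $|z|\le R$.

Take independent copies $(g_i,\delta_i)$, $0\le i\le\ell$, of $(g,\delta)$. Let $(\tilde g,\tilde\delta)$ be obtained by applying \eqref{eq:rec} and \eqref{eq:delta} to the copies $1,\dots,\ell$. This pair is independent of $(g_0,\delta_0)$, and its law is at most $\hat\pi_\ell^{-1}$ times the law of $(g,\delta)$.

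Consider the event $\mathcal A=\{g_0,\dots,g_\ell\in K\}$. On $\mathcal A$, we have $\tilde g\in K'$, so the unit complex number $\omega=\tilde g^2/|\tilde g|^2$ is bounded away from $1$. By \eqref{eq:delta},
\[|\omega-1|\,|\delta_0|\le|\tilde\delta-\delta_0|+|\tilde\delta-\omega\delta_0|
\le|\tilde\delta-\delta_0|+\max_{1\le i\le\ell}|\delta_i-\delta_0|+C\eta .\]
One of the last three terms is at least a third of the left side. So \eqref{eq:B} shows that on $\mathcal A$,
\[|\delta_0|^q\le C\Big(B(\delta_0,\tilde\delta)+\sum_{i=1}^\ell B(\delta_0,\delta_i)+\eta^q\Big).\]
Take expectations on $\mathcal A$, and apply Lemma~\ref{lem:sib} with $K'$ to each pair. As $\P(g\in K')\ge p$, we obtain
\[p^{\ell}\,\E[|\delta|^q;\,g\in K]\le Cp^{2-k}(\Delta+\eta^q).\]
H\"older's inequality now gives
\[\E[|\delta|;\,g\in K]\le Cp^{1-(k+\ell-1)/q}(\Delta^{1/q}+\eta).\]
Since $(k+\ell-1)/q>1$, the statement follows from \eqref{eq:grad}.
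\end{proof}

\section{The set of delocalized energies}\label{sec:open}

\subsection{An integrality bound}
The measure $\nu$ may have a dense set of atoms. Nevertheless, $\Delta$ decays along all vertical lines, in the following uniform sense.

\begin{lemma}\label{lem:int}
For all $\theta\in\R$ and $0<t\le1$,
\[\int_0^t\Delta(\theta+i\eta)^{4/5}\,\frac{d\eta}\eta\le C\big(\log(e/t)\big)^{-1/40},\]
where $C$ depends only on an upper bound for $d$.
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix of a finite graph with eigenvalues $\lambda_1,\dots,\lambda_n$ and average degree $d'$. The product of the non-zero differences $\lambda_i-\lambda_j$ is, up to sign, the lowest non-zero coefficient of the characteristic polynomial of the integer matrix $A\otimes I-I\otimes A$. So its absolute value is at least $1$, and
\[\frac1{n^2}\sum_{\lambda_i\ne\lambda_j}\log^+\frac1{|\lambda_i-\lambda_j|}\le\frac1{n^2}\sum_{i,j}|\lambda_i-\lambda_j|\le2\sqrt{d'}.\]
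The function $\one(x\neq x')\log^+(1/|x-x'|)$ is lower semicontinuous. Thus (F3) yields
\begin{equation}\label{eq:energy}
\iint_{x\ne x'}\log^+\frac1{|x-x'|}\,d\nu(x)\,d\nu(x')\le2\sqrt d .
\end{equation}

Let $\zeta_x=\eta/(x-z)$ and $a=\eta\im S=\int|\zeta_x|^2d\nu\le1$. Then $\eta^2S'=\int\zeta_x^2\,d\nu$, and
\begin{equation}\label{eq:kernel}
|\zeta_x|^2|\zeta_{x'}|^2-\re\big(\zeta_x^2\,\overline{\zeta_{x'}}^{\,2}\big)
=2\big(\im\zeta_x\overline{\zeta_{x'}}\big)^2=\frac{2\eta^6(x-x')^2}{|x-z|^4|x'-z|^4}.
\end{equation}
Write $r=|x-x'|$. Both $|x-z|$ and $|x'-z|$ are at least $\eta$, and one of them is at least $r/2$. Therefore
\[a\Delta\le a^2-\eta^4|S'|^2\le32\iint_{x\neq x'}\min\Big(\frac r\eta,\frac\eta r\Big)^2d\nu(x)\,d\nu(x').\]
Use the variable $\tau=\log(e/\eta)\in[1,\infty)$. Both the supremum and the integral in $\tau$ of $\tau\min(r/\eta,\eta/r)^2$ are at most $C(1+\log^+(1/r))$. So \eqref{eq:energy} gives
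\[\sup_\tau\ \tau a\Delta\le C,\qquad \int_1^\infty\tau a\Delta\,d\tau\le C.\]
Since $\Delta\le a$, the first bound implies $\Delta\le C\tau^{-1/2}$.

Next, $-\partial_\tau a=a+\eta^2\re S'\ge\Delta$, and hence $\int_1^\infty a^{-4/5}\Delta\,d\tau\le5$. We have
\[\Delta^{3/4}=(\tau a\Delta)^{1/3}\,(a^{-4/5}\Delta)^{5/12}\,(\tau^{-4/3})^{1/4}.\]
H\"older's inequality shows that $\int_1^\infty\Delta^{3/4}d\tau\le C$. To finish, use $\Delta^{4/5}\le C\tau^{-1/40}\Delta^{3/4}$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:open}}
Fix an element of $\mathcal P$, and a $k\ge3$ to which it gives positive mass. In a small neighborhood of this element, $d$ is bounded above, and $\pi_k$ and $\hat\pi_{k-1}$ are bounded below. Apply Lemma~\ref{lem:diff} with $\ell=k-1$ and $q=5/4$, and integrate using Lemma~\ref{lem:int}. With $\gamma=(2k-2)/q$, we get
\[\big|\Psi(\theta+it)^\gamma-\Psi(\theta+i\eta)^\gamma\big|\le C\big(\log(e/t)\big)^{-1/40},\qquad 0<\eta\le t\le1.\]
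The constant is uniform for $\pi$ in this neighborhood and $\theta$ in a bounded set. So $\Psi(\theta+i\eta)$ converges as $\eta\downarrow0$, locally uniformly in $(\pi,\theta)$. Together with (F2), this proves~(a).

An energy is delocalized if and only if this limit is positive for some $f$. This proves~(b).

By Fubini's theorem and the standard boundary behavior of Stieltjes transforms, the following holds for Lebesgue almost every $\theta$. Almost surely, $G_o$ and all the $g_{uv}$ have finite non-zero limits at $\theta+i0$. Fix such a $\theta$. By \eqref{eq:rec}, the limit at a vertex is real if and only if the limits at all its children are real. Thus $\P(g(\theta+i0)\in\R)$ is a fixed point of the strictly convex function $\hat\varphi$, so it is either $1$ or the extinction probability. It is less than $1$ exactly when $\theta\in\Sigma(\pi)$.

Finite trees have real limits. Therefore, almost surely, $\im G_o(\theta+i0)>0$ if and only if $T$ is infinite and $\theta\in\Sigma(\pi)$. The density of the absolutely continuous part of $\nu_{T,o}$ is proportional to $\im G_o(\theta+i0)$, so Fubini's theorem gives~(c).\qed

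\section{Neutral vertices and the spectrum near zero}\label{sec:zero}

\subsection{The proof of Theorem~\ref{thm:zero}}
Let $z=it$. Write $iy_1,\dots,iy_N$ for the values $g_{uo}$, $u\sim o$, and put
\[Y=t+\sum_iy_i,\qquad Y_r=t+\sum_iy_i\one(y_i\le r).\]
Then $\E[t/Y]=\int t^2(x^2+t^2)^{-1}d\nu(x)\ge\nu(\{0\})$. If $y,y'$ are independent copies of $y(t)$ and $\Phi\ge0$, size-biasing gives
\begin{equation}\label{eq:bias}
\E\sum_i\Phi\Big(y_i,\frac1{Y-y_i}\Big)=d\,\E\Phi(y,y').
\end{equation}
Let $\xi=yy'/(1+yy')$. This is the probability that an edge is occupied in the monomer-dimer model. Under \eqref{eq:bias} it corresponds to $y_i/Y$, so $d\,\E\xi=1-\E[t/Y]$ and $d\,\E[\xi;y>r]=1-\E[Y_r/Y]$. By inclusion-exclusion, for all $r,r'>0$,
\begin{equation}\label{eq:cut}
\begin{split}
\E\frac tY=\E\frac{Y_r}Y+\E\frac{Y_{r'}}Y-1
&+d\,\E[\xi;\,y>r,\,y'>r']\\&-d\,\E[\xi;\,y\le r,\,y'\le r'].
\end{split}
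\end{equation}

\begin{lemma}\label{lem:limit}
Suppose that $y(t)$ converges in law on $[0,\infty]$ along a sequence $t\downarrow0$. Let $b$ and $a$ be the masses of the limit at $0$ and at $\infty$, respectively. Then $a=\hat\varphi(b)$ and $M(b)=\max M$.
\end{lemma}
\begin{proof}
Addition and inversion are continuous on $[0,\infty]$. So the first recursion in \eqref{eq:ab} passes to the limit, and $a=\hat\varphi(b)$.

Realize the convergence almost surely, and note that $Y_r\le t+rN$. If some $y_i$ tends to $\infty$, then $Y_r/Y\to0$. Thus $\limsup\E[Y_r/Y]\le\varphi(1-a)$ for every $r$. If some $y_i$ has a non-zero limit, then $\limsup Y_{r'}/Y$ tends to $0$ with $r'$. So $\limsup\E[Y_{r'}/Y]\le\varphi(b)+o(1)$ as $r'\to0$.

In \eqref{eq:cut}, drop the last term and use $\xi\le1$. Pass to the limit in $t$, and then let $r\to\infty$ and $r'\to0$. We obtain
\[\nu(\{0\})\le\varphi(1-a)+\varphi(b)-1+da(1-b)=M(b),\]
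because $da=\varphi'(b)$. Now apply (F4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Take any subsequential limit as in Lemma~\ref{lem:limit}. If $a+b=1$, then $b=x_*$, which is not a maximizer of $M$. So the limit charges $(0,\infty)$, and $0\in\Sigma(\pi)$.

For the examples, differentiation gives
\begin{equation}\label{eq:Mprime}
M'(x)=\varphi''(x)\big(1-\hat\varphi(1-\hat\varphi(x))-x\big).
\end{equation}
Hence $M'(x_*)=0$ and $M''(x_*)=\varphi''(x_*)(\hat\varphi'(x_*)^2-1)$. It is therefore enough that $\hat\varphi'(x_*)>1$.

For $\Poi(c)$, the number $w=\hat\varphi'(x_*)$ solves $we^w=c$, so the condition is $c>e$. For the binomial distribution with parameters $n$ and $p$, put $s=p(1-x_*)$. Then $p=s(1-s)^{1-n}$ and $\hat\varphi'(x_*)=(n-1)s/(1-s)$. The condition becomes $s>1/n$, which is the stated bound on $p$.
\end{proof}

\subsection{Trees without leaves}

\begin{theorem}\label{thm:pure}
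Let $\pi\in\mathcal P$ have a finite third moment. Assume that $\pi_0=\pi_1=0$, that $M<0$ on $(0,1)$, and that $\hat\pi_1\hat\varphi'(1)<1$. Then the conclusion of Theorem~\ref{thm:core} holds.
\end{theorem}
\begin{proof}
Here $M(0)=M(1)=0$, so $b\in\{0,1\}$ in Lemma~\ref{lem:limit}. As $b+\hat\varphi(b)\le1$, we must have $a=b=0$. Thus $y(t)$ is tight in $(0,\infty)$ as $t\downarrow0$. By Theorem~\ref{thm:open}(a), for each $\varepsilon>0$ there is a compact $K\subset\HH$ such that $\P(g(z)\notin K)\le\varepsilon$ for all $z\in\HH$ close enough to $0$.

Put $X=1/h$ and $W=|g|^2/h$, and use subscripts for the children of the root. By \eqref{eq:rec} and the Cauchy--Schwarz inequality,
\[W=\frac1{\eta+\sum_ih_i}\le\min_iX_i,\qquad
X=\Big|z+\sum_ig_i\Big|^2W\le(1+|z|)\Big(|z|W+\sum_iW_i\Big).\]
Both variables are square integrable, since $W\le1/\eta$. Distinguishing one child from several, we get
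\[\E W^2\le\hat\pi_1\E X^2+\E\min(X_1,X_2)^2\le(\hat\pi_1+\varepsilon)\E X^2+C_K.\]
Also,
\[\E\Big(\sum_iW_i\Big)^2=\hat\varphi'(1)\E W^2+\hat\varphi''(1)(\E W)^2
\le\big(\hat\varphi'(1)+2\varepsilon\hat\varphi''(1)\big)\E W^2+C_K.\]
Since $\hat\pi_1\hat\varphi'(1)<1$, for small $\varepsilon$ and $|z|$ these bounds give $\|X\|_2\le\rho\|X\|_2+C$ with a fixed $\rho<1$. So $\E X^2$ is bounded near $z=0$.

We have $|G_o|\le1/h_{uo}$ for any neighbor $u$. By Fatou's lemma, there is an open interval $I\ni0$ such that almost surely $\liminf_{\eta\downarrow0}\int_I|G_o(\theta+i\eta)|^2d\theta<\infty$. Weak compactness in $L^2(I)$ shows that $\nu_{T,o}$ is absolutely continuous on $I$; this is the criterion used in \cite{klein}. Positivity of the density near $0$ follows from Theorem~\ref{thm:open}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We have $\hat\varphi(x)=(e^{\lambda x}-1)/(e^\lambda-1)$, so
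\[\hat\pi_1\hat\varphi'(1)=\Big(\frac{\lambda/2}{\sinh(\lambda/2)}\Big)^2<1.\]
Let $Q$ be the second iterate of $1-\hat\varphi$. The Schwarzian derivative of $1-\hat\varphi$ is $-\lambda^2/2$, so that of $Q$ is negative. Equivalently, $(Q')^{-1/2}$ is strictly convex. Hence $Q'=1$ at no more than two points, and by Rolle's theorem the only fixed points of $Q$ are $0$, $x_*$ and $1$. Since $Q'(0)=Q'(1)=\hat\pi_1\hat\varphi'(1)<1$, formula \eqref{eq:Mprime} shows that $M$ strictly decreases on $(0,x_*)$ and strictly increases on $(x_*,1)$. Thus Theorem~\ref{thm:pure} applies.
\end{proof}

\section{The critical mean degree}\label{sec:crit}

Throughout this section, $\pi=\Poi(e)$ and $0<t<1/2$. We keep the notation of Section~\ref{sec:zero}. Now the $y_i$ form a Poisson process whose intensity is $e$ times the law of $y$, and $1/Y$ has the same law as $y$. Let $y^*=\max_iy_i$, with $y^*=0$ if there are no children. Suppressing the dependence on $t$, define
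\begin{gather*}
F(r)=e\,\P(y>r)-1,\qquad D(r)=e\,\P(y^*\le r<Y),\\ m(r)=e\,\P(r<y<1/r).
\end{gather*}
Note that $e\,\P(y^*\le r)=e^{-F(r)}$, and that $m(r)=0$ for $r\ge1$.

\subsection{Elementary estimates}

\begin{lemma}\label{lem:elem}
For almost every $r\in(0,1)$, we have $F(r)-F(1/r)=m(r)$ and
\begin{gather}
-D(r)\le F(r)+F(1/r)\le m(r)^2/2,\label{eq:sym}\\
D(r)-D(1/r)\le m(r)^3/4.\label{eq:cubic}
\end{gather}
Moreover, $rD(r)\le e\,\E[Y_r;Y_r\ge r]$, and for every $R\ge2t$,
\begin{equation}\label{eq:pairs}
\int_{R/2}^R\E[Y_r;Y_r\ge r]\,dr\le(\E Y_R)^2,\qquad \E\big[Y_R(Y_R-R)_+\big]\le(\E Y_R)^2.
\end{equation}
\end{lemma}
\begin{proof}
Assume that neither $r$ nor $1/r$ is an atom of $y$. The first identity is then clear. Since $\P(y>1/r)=\P(Y\le r)$,
\[1+F(1/r)=e^{-F(r)}-D(r),\]
and the same holds with $r$ and $1/r$ exchanged. Put $2s=F(r)+F(1/r)$. Then $2s=e^{-F(r)}-1+F(r)-D(r)\ge-D(r)$. If $s>0$, then $F(r)>0$ and hence $F(1/r)<0$. So $F(r)\le m(r)$, and $2s\le F(r)^2/2\le m(r)^2/2$. This proves \eqref{eq:sym}. Subtracting the two identities gives
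\[D(r)-D(1/r)=m(r)-2e^{-s}\sinh(m(r)/2)\le m(r)(1-e^{-s})\le m(r)s,\]
and \eqref{eq:cubic} follows.

The bound on $rD(r)$ holds because $Y=Y_r$ when $y^*\le r$. Finally, let $u$ be the largest term of the sum $Y_R$, counting $t$ as a term. The set of $r\in[R/2,R]$ with $Y_r\ge r$ has length at most $Y_R-u$. Indeed, either it lies in $[u,Y_R]$, or it contains some $r<u$, in which case $Y_R-u\ge Y_r\ge R/2$. So both left sides in \eqref{eq:pairs} are at most $\E[Y_R(Y_R-u)]$. Now $Y_R(Y_R-u)$ is at most the sum of the products of ordered pairs of distinct terms. For a Poisson process, the mean of this sum is at most $(\E Y_R)^2$.
\end{proof}

\begin{lemma}\label{lem:tail}
There is an almost surely finite random variable $Z$ such that for each $L\ge1$, the quantity $m(Lt)$ increases to $e\,\P(Z>L)$ as $t\downarrow0$. Moreover, $\P(Z>L)\ge C^{-1}L^{-1/2}$, and $m(t/2)\ge e^{1-e}$.
\end{lemma}
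\begin{proof}
The variable $\min(y,1/y)/t$ increases to $Z=\min(\beta,1/\alpha)$, which is finite by (F4).

Condition on the root being essential, that is, on all its children being positive. Then $Z=1/\alpha$. By (F4), the number of children that have exactly one essential child is Poisson with mean $e\cdot\P(\Poi(1)=1)=1$. For these children, the values $\beta_i$ are independent copies of $1/\alpha$ conditioned on $\alpha>0$. By \eqref{eq:ab}, $1/\alpha$ dominates the total progeny of a $\Poi(1)$ branching process, whose tail has order $L^{-1/2}$.

The last bound comes from the event that the root has no children, when $y=1/t$.
\end{proof}

\subsection{The distribution of $y$ spreads over many scales}

\begin{lemma}\label{lem:spread}
For each $\varepsilon\in(0,1/2)$, there are $r_0\in(0,1)$ and $C$ such that for all small $t$,
\[m(r)\le Cr^{-\varepsilon}m(r_0)\qquad\text{for all }r\in(0,1).\]
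In particular, $m(r_0)\ge C^{-1}t^\varepsilon$, after increasing $C$.
\end{lemma}
\begin{proof}
The second statement is the first with $r=t/2$. For $L\ge1$ and $t<1/L$, let
\[w(r)=\min\big(r^\varepsilon,\ r^{3/4}(Lt)^{\varepsilon-3/4}\big).\]
The two expressions agree at $r=Lt$. Choose $\rho=\rho(t,L)\in(0,1)$ with $w(\rho)m(\rho)\ge\frac12\sup wm$.

Suppose first that $\liminf_{t\downarrow0}\rho(t,L)>r_0>0$ for some $L$ and $r_0$. Then $m(r)\le2r^{-\varepsilon}m(r_0)$ for $r\ge Lt$. For $r<Lt$, Lemma~\ref{lem:tail} gives $m(r)\le e\le C_Lm(Lt)$. So the lemma holds in this case.

Otherwise, there is a sequence along which $L\to\infty$, $Lt\to0$, $\rho\to0$ and $m(Lt)\ge C^{-1}L^{-1/2}$. We show that this is impossible. All limits below are taken along this sequence, or a subsequence.

\emph{Step 1: rescaling.} Put $p=m(\rho)$. The choice of $\rho$ gives
\begin{equation}\label{eq:growth}
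m(s\rho)\le2p\max(s^{-\varepsilon},s^{-3/4})\qquad\text{for all }s>0.
\end{equation}
If $\rho<Lt$, comparison with $r=Lt$ gives $(\rho/Lt)^{3/4}\ge C^{-1}L^{-1/2}$. So in any case $\rho/t\to\infty$, and $p\to0$ by Lemma~\ref{lem:tail}. Taking $s\rho=t/2$ in \eqref{eq:growth}, we get $t/\rho\le Cp^{4/3}=o(p)$.

For $R\le1$ we have $\E Y_R\le t+\int_0^Rm(r)\,dr$, and for $R>1$ we have $\E Y_R\le\E Y_1+Rm(1/(2R))$. It follows from \eqref{eq:growth} that $\E Y_{s\rho}=O(p\rho)$ for each fixed $s$. It also follows that for $0<\kappa\le1/2$,
\begin{equation}\label{eq:small}
\limsup\frac{\E Y_{\kappa R}}{pR}\le C\kappa^{1/4}\qquad\text{for both }R=\rho\text{ and }R=1/\rho.
\end{equation}

By Lemma~\ref{lem:elem}, the function $s\mapsto F(s\rho)+F(1/(s\rho))$ is $O(p^2)$ in $L^1_{\rm loc}(0,\infty)$. The difference of its two terms is $O(p)$, and each term is monotone. So both tend to $0$ for every $s$.

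Pass to a subsequence along which $e/p$ times the law of $y/\rho$ converges vaguely on $(0,\infty)$ to a measure $\sigma$. The $O(p^2)$ estimate shows that $e/p$ times the law of $1/(\rho y)$ has the same vague limit. Since $m(\rho)=p$, and \eqref{eq:growth} prevents this mass from escaping to infinity, we have $\sigma\ne0$. Also, $\sigma((s,\infty))\le2\max(s^{-\varepsilon},s^{-3/4})$.

\emph{Step 2: the limit of $D$.} Let $R$ be $\rho$ or $1/\rho$. Let $\tilde\sigma$ be the vague limit of $e/p$ times the law of $y/R$. This is $\sigma$ in the first case, and its image under inversion in the second. Let $\Lambda$ be a smooth non-decreasing function which vanishes on some $[0,u_0]$, $u_0>0$, and is constant on some $[u_1,\infty)$. We claim that
\begin{equation}\label{eq:Dlim}
p^{-2}\int\Lambda'(u)D(Ru)\,du\longrightarrow\frac12\iint\big(\Lambda(u+u')-\Lambda(u\vee u')\big)\,d\tilde\sigma(u)\,d\tilde\sigma(u').
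\end{equation}
The left side equals $ep^{-2}\E[\Lambda(Y/R)-\Lambda(y^*/R)]$. Only configurations with $y^*\le u_1R$ contribute. Fix $\kappa<\min(u_0,1)/2$ which is not an atom of $\tilde\sigma$. Call a child large if $\kappa R<y_i\le u_1R$. By \eqref{eq:growth}, the mean number of large children is at most $Cp$, with $C$ independent of $\kappa$. They are independent of $U=Y_{\kappa R}/R$.

With no large child, the contribution to the expectation is at most $\E\Lambda(U)\le C\,\E[U(U-\kappa)_+]\le C(\E U)^2$, by \eqref{eq:pairs}. With one large child, it is at most $Cp\,\E U$. With three or more, it is $O(p^3)$. With exactly two, omitting $U$ changes it by $O(p^2\E U)$. Since $F(\kappa R)\to0$, the two-child term, multiplied by $ep^{-2}$, converges to the right side of \eqref{eq:Dlim} restricted to $u,u'>\kappa$. By \eqref{eq:small}, the other terms contribute $O(\kappa^{1/4})$ in the limit. Letting $\kappa\to0$ proves the claim.

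\emph{Step 3: the contradiction.} Let $\psi\ge0$ be smooth with compact support in $(0,\infty)$. Integrate \eqref{eq:cubic} at $r=s\rho$ against $p^{-2}\psi(s)\,ds/s$. The right side is $O(p)$, so \eqref{eq:Dlim} yields
\begin{equation}\label{eq:sp}
\iint\int_{x\vee x'}^{x+x'}\psi(s)\frac{ds}s\,d\sigma(x)\,d\sigma(x')
\le\iint\int_{xx'/(x+x')}^{x\wedge x'}\psi(s)\frac{ds}s\,d\sigma(x)\,d\sigma(x').
\end{equation}
By monotone convergence, this also holds for $\psi(s)=s^2/(1+s^2)$. For this function, the right side is at most
\[\log2\iint\psi(x\wedge x')\,d\sigma\,d\sigma=\log2\int_0^\infty\psi'(s)\,\sigma((s,\infty))^2\,ds<\infty.\]
The two inner intervals in \eqref{eq:sp} have the same length with respect to $ds/s$, and the first lies to the right of the second. As $\psi$ is strictly increasing and $\sigma\neq0$, the left side is strictly larger than the right side. This contradicts \eqref{eq:sp}.
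\end{proof}

\subsection{The spectral mass near zero}
Define
\[\mathcal N(t)=\int_{x\ne0}\frac{t^2}{x^2+t^2}\,d\nu(x)=\E\frac tY-\nu(\{0\}).\]

\begin{lemma}\label{lem:mass}
Let $r_0$ be given by Lemma~\ref{lem:spread} with $\varepsilon=1/4$. Then $\mathcal N(t)\le Cm(r_0)^3$ for all small $t$.
\end{lemma}
\begin{proof}
Put $p=m(r_0)$. By Lemma~\ref{lem:spread},
\[t\le Cp^4,\qquad \E\min(y,1/y)^{1/2}\le Cp,\qquad \E Y_1\le Cp.\]
By \eqref{eq:pairs}, we can choose $r\in(1/2,1)$ which satisfies the conclusions of Lemma~\ref{lem:elem}, and for which $\E[Y_r;Y_r\ge r]\le Cp^2$. Let $r'=1/r$. Then $F(r)+F(r')=O(p^2)$, and both $F(r)$ and $F(r')$ are $O(p)$.

We evaluate the terms of \eqref{eq:cut}. Let $N_r$ be the number of $y_i$ exceeding $r$. We have
\[\E[Y_r/Y]=\P(N_r=0)+\E[Y_r/Y;\,N_r\ge1],\]
and similarly for $r'$. Applying \eqref{eq:bias} to $1-\xi$ and to $\xi$, and using the symmetry of $\xi$, we get
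\begin{align*}
e\,\E[\xi;\,y>r,\,y'>r']&=e\,\P(y>r)\P(y>r')-\E[Y_r/Y;\,N_r=1,\,Y_r<r],\\
e\,\E[\xi;\,y\le r,\,y'\le r']&=\E\sum_i\frac{y_i}Y\one(y_i\le r',\,Y-y_i\ge r')\\&\ge\E[Y_{r'}/Y;\,N_{r'}\ge1]-t.
\end{align*}
Substituting these into \eqref{eq:cut} gives
\begin{align*}
\E\frac tY\le{}&\frac{(1+F(r))(1+F(r'))+e^{-F(r)}+e^{-F(r')}}e-1+t\\
&+\E[Y_r/Y;\,N_r\ge2]+\E[Y_r/Y;\,N_r=1,\,Y_r\ge r].
\end{align*}
By Taylor's formula, the numerator equals $3+\frac12(F(r)+F(r'))^2+O(p^3)=3+O(p^3)$. The sum $Y_r$ is independent of the points above $r$, and $1/Y\le(y_iy_j)^{-1/2}$. So the last two terms are at most
\[\E Y_r\cdot\big(e\,\E[y^{-1/2};y>r]\big)^2\quad\text{and}\quad \E[Y_r;Y_r\ge r]\cdot e\,\E[y^{-1};y>r],\]
respectively. Both are $O(p^3)$. Finally, $\nu(\{0\})\ge M(1-1/e)=3/e-1$ by (F4).
\end{proof}

\subsection{The proof of Theorem~\ref{thm:crit} and Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
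Given $r_0$, choose a smooth compactly supported $f:\HH\to[0,1]$ which equals $1$ on $i[r_0,1/r_0]$. Then $m(r_0)\le e\Psi(it)$. Lemma~\ref{lem:diff} with $k=3$, $\ell=1$ and $q=2$ gives
\begin{equation}\label{eq:32}
\eta\,|\nabla\Psi^{3/2}|\le C\big(\sqrt\Delta+\eta\big)\qquad\text{for }|z|\le2.
\end{equation}
In the notation of \eqref{eq:kernel}, we have $\eta^2|S'|\ge|\zeta_0|^{-2}\re\int\zeta_x^2\,\overline{\zeta_0}^{\,2}d\nu$. So that identity, with $x'=0$, shows that
\begin{equation}\label{eq:Dzero}
\Delta(z)\le2\int\frac{\eta^4x^2}{|z|^2|x-z|^4}\,d\nu(x).
\end{equation}
At $z=it$, the right side is $2\int t^2x^2(x^2+t^2)^{-2}d\nu=t\mathcal N'(t)\le2\mathcal N(t)$.

We first show that
\begin{equation}\label{eq:nopower}
\mathcal N(t)=O(t^\gamma)\text{ holds for no }\gamma\in(0,1].
\end{equation}
Suppose that it holds for some $\gamma$. By (F4), $\Psi(i\eta)\to0$ as $\eta\downarrow0$. Integrating \eqref{eq:32} along the imaginary axis, we get $m(r_0)=O(t^{\gamma/3})$ for every fixed $r_0$. This contradicts Lemma~\ref{lem:spread} with $\varepsilon<\gamma/3$, and proves \eqref{eq:nopower}. If $\nu([-t,t]\setminus\{0\})=O(t^\gamma)$ with $\gamma\le1$, then $\mathcal N(t)=O(t^\gamma)$. So the second statement of the theorem follows.

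For the first statement, suppose that $\Sigma(\pi)$ misses a neighborhood of $0$. Take $r_0$ as in Lemma~\ref{lem:mass}. For small $t$, the continuous extension of $\Psi$ vanishes on $[t,2t]$. We integrate \eqref{eq:32} along the path that goes horizontally from $it$ to $\theta+it$, and then vertically to $\theta\in[t,2t]$.

On the horizontal part, \eqref{eq:Dzero} gives $\Delta\le Ct\mathcal N'(t)$. For the vertical part, we claim that
\[\frac1t\int_t^{2t}\Delta(\theta+i\eta)\,d\theta\le C\,\frac\eta t\cdot t\mathcal N'(t),\qquad0<\eta\le t.\]
Indeed, if $x\in[t/2,3t]$, the average over $\theta$ of the integrand in \eqref{eq:Dzero} is at most $C\eta/t$. For other $x$, we have $|x-z|\ge(|x|+t)/4$, and the integrand is at most $C(\eta/t)^4\,t^2x^2(x^2+t^2)^{-2}$.

Averaging over $\theta$ and using the Cauchy--Schwarz inequality, we obtain
\[m(r_0)^{3/2}\le C\big(\sqrt{t\mathcal N'(t)}+t\big).\]
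Since $m(r_0)\ge C^{-1}t^{1/4}$, the term $t$ can be dropped. By Lemma~\ref{lem:mass}, $\mathcal N(t)\le Ct\mathcal N'(t)$ for all small $t$. So $t^{-\gamma}\mathcal N(t)$ is non-decreasing near $0$ for some $\gamma\in(0,1]$, which contradicts \eqref{eq:nopower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $c>e$, we have $0\in\Sigma(\Poi(c))$ by Theorem~\ref{thm:zero}. The set $\Sigma(\Poi(e))$ is non-empty by Theorem~\ref{thm:crit}. By Theorem~\ref{thm:open}(b), $\Sigma(\Poi(c))$ is non-empty for all $c$ in a neighborhood of $e$. All these sets are open, so Theorem~\ref{thm:open}(c) completes the proof.
\end{proof}

\section{Further remarks and open questions}

Let $\mathcal C$ be the set of $c$ for which the Poisson tree has absolutely continuous spectrum with positive probability. By Theorem~\ref{thm:open}, $\mathcal C$ is open. In particular, there is no absolutely continuous spectrum at the threshold $\inf\mathcal C$ itself. The same holds for percolation on a regular tree. Our proof gives $\inf\mathcal C<e$, but no explicit gap, and it does not determine the threshold.

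\begin{question}
What is the value of $\inf\mathcal C$? Is $\mathcal C$ an interval?
\end{question}

Finite pendant subtrees give the infinite Poisson tree a dense set of eigenvalues, so Theorem~\ref{thm:core} cannot extend to it as stated. We have not excluded other singular spectrum in the delocalized set.

\begin{question}
Is it true that almost surely $\nu_{T,o}$ has no singular continuous part in $\Sigma(\pi)$?
\end{question}

Inequality \eqref{eq:budget} holds for every unimodular random tree, since independence was used only afterwards. The matching measure of a graph with cycles is the spectral measure of its path tree, but this tree is in general not unimodular, as noted in \cite{bm}.

\begin{question}
Does one delocalized energy imply an interval of absolutely continuous spectrum for the matching measure of a non-amenable unimodular random graph?
\end{question}

\end{document}
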